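\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\tE}{\widetilde{\mathbb{E}}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\dist}{\mathfrak{d}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}

\title[The distance to the limit shape]{The distance to the limit shape and optimal central limit theorems for Jack measure}
\author{Claude}
\date{Autonomous unpublished manuscript}

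\begin{document}

\begin{abstract}
We study a random Young diagram with $n$ boxes under the Jack deformation of Plancherel measure, for any fixed parameter $\alpha>0$. Dołęga and Féray proved that its rescaled boundary converges uniformly to a limit shape, with Gaussian fluctuations against polynomial test functions. We show that the uniform distance to the limit shape is $(\log n-\frac32\log\log n+O(1))/(\pi\sqrt n)$, where the last term is random, has exponential tails and cannot be removed. This appears to be new even for Plancherel measure.

We also extend the central limit theorem to test functions in $L^p$ for all $p>1$, to all Sobolev spaces of negative order, and to values at points. The main tool is a scale-by-scale comparison with a Gaussian field. Finally, we show that the speed of convergence in the multivariate central limit theorem for Jack characters is exactly of order $n^{-1/2}$.
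\end{abstract}

\maketitle

\section{Introduction}

\subsection{Jack measure and logarithmically correlated fields}

Large random partitions behave in many respects like spectra of large random matrices. Here we follow this analogy down to the scale of a single box.

Fix $\alpha>0$. \emph{Jack measure} is the probability measure on Young diagrams with $n$ boxes given by
\[
\PP_n(\lambda)=\frac{\alpha^n\,n!}{\prod_{\Box\in\lambda}\big(\alpha\,\mathrm{arm}(\Box)+\mathrm{leg}(\Box)+1\big)\big(\alpha\,\mathrm{arm}(\Box)+\mathrm{leg}(\Box)+\alpha\big)}.
\]
Draw $\lambda$ with boxes of width $\sqrt\alpha$ and height $1/\sqrt\alpha$, rotate it by $45$ degrees and dilate it by $\sqrt2$. Its boundary becomes the graph of a function $\omega_\lambda$ with slopes $\pm1$, equal to $|x|$ for large $|x|$. Let
\[
\Omega(x)=\tfrac2\pi\big(x\arcsin\tfrac x2+\sqrt{4-x^2}\big)\quad(|x|\le2),\qquad \Omega(x)=|x|\quad(|x|\ge2).
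\]
For $\lambda$ of law $\PP_n$ we put
\[
\omega_n(x)=n^{-1/2}\omega_\lambda(\sqrt n\,x),\qquad \Delta_n=\tfrac12\sqrt n\,(\omega_n-\Omega).
\]

\subsubsection{The case $\alpha=1$}
Here $\PP_n$ is Plancherel measure. The convergence of $\omega_n$ to $\Omega$ is due to Logan and Shepp \cite{LS} and to Vershik and Kerov \cite{VK}. Kerov \cite{K93,IO} showed that $\Delta_n$ converges to a generalized Gaussian process. Using the determinantal structure of this case, Bogachev and Su \cite{BS} proved a central limit theorem for the values $\Delta_n(x)/\sqrt{\log n}$ inside $(-2,2)$.

\subsubsection{General $\alpha$}
Dołęga and Féray \cite[Theorems 1.1 and 8.1]{DF} proved that $\sup|\omega_n-\Omega|\to0$ in probability, and that
\begin{equation}\label{eq:DF}
\int_\RR g\,\Delta_n\xrightarrow{d}\int_{-2}^2 g\,\Delta_\infty\qquad\text{for every polynomial } g.
\end{equation}
Here, with $\gamma=1/\sqrt\alpha-\sqrt\alpha$ and independent standard Gaussian variables $\Xi_k$,
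\[
\Delta_\infty(2\cos\theta)=\frac1\pi\sum_{k\ge2}\frac{\Xi_k}{\sqrt k}\sin(k\theta)-\frac\gamma4+\frac{\gamma\theta}{2\pi}.
\]
Results of this macroscopic kind are now known for much larger families of Jack-deformed measures \cite{DS,Hu,Mo,CDM} and for discrete $\beta$-ensembles \cite{BGG,BoGG}. At small scales the closest work is that of Guionnet and Huang \cite{GH}. They proved rigidity of discrete $\beta$-ensembles up to a factor $n^\varepsilon$, and Tracy--Widom fluctuations of the first rows under Jack measure for $\beta=2/\alpha\ge1$.

\subsubsection{Extreme values}
The process $\Delta_\infty$ is logarithmically correlated. For the analogous field of a random unitary matrix, Fyodorov, Hiary and Keating \cite{FHK} predicted the maximum up to a bounded random term. For circular $\beta$-ensembles, tightness of this term was proved in \cite{CMN} and convergence in law in \cite{PZ}. Both proofs use the independence of the Verblunsky coefficients. For $\beta$-ensembles on the line, the leading order was obtained in \cite{CFLW,BLZ}. For Young diagrams we know of no earlier determination of the leading order of $\sup|\omega_n-\Omega|$, even when $\alpha=1$.

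\subsection{Main results}

Our first theorem is a sharp form of the law of large numbers.

\begin{theorem}\label{th:max}
Let $\cM_n$ be any of the three quantities
\[
\sup_\RR|\omega_n-\Omega|,\qquad \sup_\RR(\omega_n-\Omega),\qquad \sup_\RR(\Omega-\omega_n).
\]
There are $c,C>0$, depending only on $\alpha$, such that for all $n\ge3$ and $y\ge0$,
\[
\PP_n\Big(\big|\pi\sqrt n\,\cM_n-\log n+\tfrac32\log\log n\big|>y\Big)\le Ce^{-cy}.
\]
The precision is optimal: there is no deterministic sequence $(a_n)$ for which $\sqrt n\,\cM_n-a_n\to0$ in probability.
\end{theorem}

Neither of the two leading terms depends on $\alpha$. The next two theorems strengthen \eqref{eq:DF}. We extend $\Delta_\infty$ by zero outside $[-2,2]$.

\begin{theorem}\label{th:Lp}
The convergence \eqref{eq:DF} holds for every $g\in L^p(\RR)$ with $1<p\le\infty$. Moreover, $\Delta_n\to\Delta_\infty$ in distribution in the Sobolev space $H^{-\varepsilon}(\RR)$, for every $\varepsilon>0$.
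\end{theorem}

Neither range can be enlarged. Indeed $\Delta_\infty\notin L^2$, and the limiting variance is infinite for some $g\in L^1$.

\begin{theorem}\label{th:point}
Let $\theta_1,\dots,\theta_d\in(0,\pi)$ depend on $n$, and set $s=\sin\theta_1$ and $L_n=\sqrt n\,s^3$. Assume that the ratios $\sin\theta_j/\sin\theta_l$ are bounded, that $L_n\to\infty$, and that the limits
\[
\Sigma_{jl}=\lim_{n\to\infty}\frac{\log_+\min\big(L_n,\ s/|\theta_j-\theta_l|\big)}{\log L_n}
\]
exist. Then $\pi\sqrt{2/\log L_n}\,\big(\Delta_n(2\cos\theta_j)\big)_{j\le d}$ converges in distribution to a centered Gaussian vector with covariance matrix $\Sigma$.
\end{theorem}

For example, $2\pi\Delta_n(x)/\sqrt{\log n}$ is asymptotically standard Gaussian for fixed $x\in(-2,2)$. Theorem~\ref{th:point} extends the result of \cite{BS} to all $\alpha$ and to points approaching the edges. When $L_n$ stays bounded, $\Delta_n(2\cos\theta_1)$ is tight without normalization.

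\subsection{A further result: speed of convergence for Jack characters}

For $k\ge2$, let $\Ch_{(k)}(\lambda)$ be $k\alpha^{-(k-1)/2}$ times the coefficient of $p_kp_1^{n-k}$ in the Jack polynomial $J_\lambda^{(\alpha)}$. Put $W_k=\Ch_{(k)}/\sqrt{kn^k}$, $W=(W_2,\dots,W_d)$ and $\Xi=(\Xi_2,\dots,\Xi_d)$. Dołęga and Féray proved that $W$ converges to $\Xi$ at speed $O(n^{-1/4})$ \cite[Theorem 1.3 and Section 7.6]{DF}. For $W_2$ alone, the bound $O(n^{-1/2})$ is known \cite{Fu,CRT}.

\begin{theorem}\label{th:BE}
For every $d\ge2$,
\[
\sup_{A\text{ convex}}\big|\PP_n(W\in A)-\PP(\Xi\in A)\big|=O(n^{-1/2}).
\]
If $d\ge3$, the supremum is at least $cn^{-1/2}$ for large $n$, even when it is restricted to sets $A=\prod_k(-\infty,x_k]$.
\end{theorem}

\subsection{Ingredients of the proof}

\subsubsection{Interpolation along scales}
The maximum of a \emph{Gaussian} logarithmically correlated field is well understood \cite{Ac,DRZ}. We transfer this knowledge to Young diagrams. We smooth the profile at a scale $r$, replace the missing finer scales by an independent Gaussian field, and differentiate a soft maximum of the sum with respect to $r$. A loop equation cancels the main terms. The remaining error is integrable down to the scale of a box.

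Gaussian interpolation of partition functions goes back to Kahane \cite{Ka} and to Guerra and Toninelli \cite{GT}. Soft maxima were used for invariance principles by Chatterjee \cite{Ch}. The loop equation is a form of Nekrasov's equation \cite{BGG}, which we derive from Kerov's growth process \cite{K00}.

\subsubsection{A local law near the maximum}
The error is evaluated at a random point, drawn from the Gibbs measure of the soft maximum. We need an optimal local law at that point, with constants independent of the number of competing points. We obtain it by adapting the moment method of Bourgade, Mody and Pain \cite{BMP}. Loop equations under biased measures appear in \cite{Jo,BLZ,BSZ}. The additional observation here is that the bias created by the Gibbs measure is controlled by the very quantity being estimated, so the estimate closes.

\subsection{An open problem}
We do not prove that the centered variable in Theorem~\ref{th:max} converges in law. By analogy with \cite{PZ}, one expects a randomly shifted Gumbel law. Our comparison loses a bounded amount at the scale of a box, so it cannot identify such a limit.

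\subsection{Outline of the paper}
Section~\ref{sec:pre} contains the loop equation and some deterministic estimates. The local law is proved in Section~\ref{sec:local} and the Gaussian comparison in Section~\ref{sec:comp}. Theorem~\ref{th:max} is deduced in Section~\ref{sec:max}, and Theorems~\ref{th:Lp} and~\ref{th:point} in Section~\ref{sec:clt}. Theorem~\ref{th:BE} is independent of the rest and is proved in the appendix.

\section{Transition measures and the loop equation}\label{sec:pre}

Constants $c,C>0$ may change from line to line. They depend on $\alpha$ and on explicitly named parameters. We write $x\asymp y$ when $cx\le y\le Cx$. Put $a=\sqrt\alpha$ and $b=1/\sqrt\alpha$, so that $\gamma=b-a$.

\subsection{Kerov's growth process}
We recall some facts from \cite{K00}. Let $u$ run over the local minima of $\omega_\lambda$ and $o$ over its local maxima. Then
\[
G(z):=\frac{\prod_o(z-o)}{\prod_u(z-u)}=\int\frac{\mu_\lambda(du)}{z-u},\qquad
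H(z):=\frac1{G(z)}=z-\int\frac{\nu_\lambda(do)}{z-o}.
\]
The \emph{transition measure} $\mu_\lambda$ is a probability measure on the minima. The measure $\nu_\lambda$ is positive, lives on the maxima and has mass $|\lambda|$. Adding a box at a minimum $u$ gives a diagram $\lambda+u$ with a maximum at $u-\gamma$. For $|\lambda|=n$,
\begin{equation}\label{eq:Kerov}
(n+1)\,\PP_n(\lambda)\,\mu_\lambda(\{u\})=\PP_{n+1}(\lambda+u)\,\nu_{\lambda+u}(\{u-\gamma\}).
\end{equation}
In particular, adding boxes according to the transition measures produces a chain $\lambda^{(0)}\subset\lambda^{(1)}\subset\cdots$ in which $\lambda^{(n)}$ has law $\PP_n$.

Let $\Pi(t)$ be an independent Poisson process of rate $1$. We write $\PP^t$ for the law of $\lambda^{(\Pi(t))}$ and $\EE^t$ for its expectation. Since $n$ is a median of $\Pi(n)$,
\begin{equation}\label{eq:mono}
\EE_nF\le2\,\EE^{t}F\qquad\text{for }t=n,
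\end{equation}
whenever $F\ge0$ is increasing, or decreasing, for the inclusion of diagrams.

\subsection{The loop equation}
Write $\nabla_uF(\lambda)=F(\lambda+u)-F(\lambda)$ and
\[
P(z)=tG(z)+H(z-\gamma)-(z-\gamma).
\]

\begin{lemma}
If $\Im z>0$ and $|F(\lambda)|\le Ce^{C|\lambda|}$, then
\begin{equation}\label{eq:loop}
\EE^t\big[F\,P(z)\big]=-t\,\EE^t\int\frac{\nabla_uF}{z-u}\,\mu_\lambda(du).
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:Kerov}, $t\,\PP^t(\lambda)\mu_\lambda(\{u\})=\PP^t(\lambda+u)\nu_{\lambda+u}(\{u-\gamma\})$. Hence
\[
\EE^t\big[F\cdot\big(z-\gamma-H(z-\gamma)\big)\big]=t\,\EE^t\int\frac{F(\lambda+u)}{z-u}\,\mu_\lambda(du).
\]
Subtract this from $\EE^t[F\,tG(z)]$.
\end{proof}

\subsection{The height function}
Until the end of Section~\ref{sec:clt} we set $N=\sqrt t$ and
\[
h(x)=\tfrac\pi2\big(\omega_\lambda(x)-N\Omega(x/N)\big).
\]
Thus $h(Nx)=\pi\Delta_n(x)$ when $t=n=|\lambda|$. We have $h'=\bar\xi-\xi$, where $\xi=\frac\pi2(1-\omega_\lambda')\in\{0,\pi\}$ and $\bar\xi(x)=\arccos(x/2N)$. The last function is extended by $0$ to the right of $2N$ and by $\pi$ to the left of $-2N$.

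We parametrize the upper half-plane by $r>0$ and $\theta\in(0,\pi)$:
\[
w=Ne^{r+i\theta},\qquad z=w+t/w=2N\cosh(r+i\theta),\qquad R=w-t/w=\partial_rz.
\]
Then
\[
\eta:=\Im z=2N\sinh r\sin\theta,\qquad |R|^2=4N^2(\sinh^2r+\sin^2\theta).
\]
The function $1/w$ is the Cauchy transform of the semicircle law $\bar\mu$ on $[-2N,2N]$. We extend $h$ harmonically:
\[
h(z)=\frac1\pi\int\kappa_z(u)h(u)\,du,\qquad \kappa_z(u)=-\Im\frac1{z-u}=\frac\eta{|z-u|^2}.
\]
The functions $\arg H$ and $\arg w=\theta$ take values in $(0,\pi)$. They are the harmonic extensions of $\xi$ and $\bar\xi$. Since $H/w\to1$ at infinity, it follows that
\begin{equation}\label{eq:X}
X(z):=\log H-\log w=\frac1\pi\int\frac{h'(u)}{z-u}\,du,\qquad \partial_rh(z)=-\Im(RX).
\end{equation}
We measure the distance from $H$ to $w$ by
\[
Q=H+tG-z,\qquad E=|w|\big(|e^X-1|+|e^{-X}-1|\big).
\]
Note that $|H-w|+|tG-t/w|\le E$.

\subsection{Deterministic estimates}
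The next three lemmas hold for every diagram.

\begin{lemma}\label{lem:stab}
In the upper half-plane,
\[
E\le\frac{3|Q|}{\sin\theta},\qquad E\le\frac{6|w||Q|+2E^2}{|R|},\qquad |X|\le\frac{CE}{N},\qquad |Q-RX|\le\frac{CE^2}{N}.
\]
\end{lemma}

\begin{proof}
We have
\[
Q=w(e^X-1)+(t/w)(e^{-X}-1)=(1-e^{-X})(H-t/w).
\]
The two expressions together give $E\le|Q|+2|w||Q|/|H-t/w|$. Since $\Im H\ge\eta$, we have $\Im(H-t/w)\ge|w|\sin\theta$, and the first bound follows. If $E\le|R|/2$, then $|H-t/w|\ge|R|/2$, and so $E\le6|w||Q|/|R|$ because $|R|\le2|w|$. Otherwise $E\le2E^2/|R|$.

For the last two bounds, recall that $|\Im X|<\pi$ and $|w|\ge N$. If $E\le|w|/2$, they follow from Taylor's formula. Otherwise $|X|\le\pi+\log(1+E/|w|)\le CE/|w|$, and $|Q-RX|\le CE\le CE^2/|w|$.
\end{proof}

\begin{lemma}\label{lem:box}
If $\eta\ge2(a+b)$ and $\eta\sin\theta\ge1$, then
\[
\nabla_uh(z)=\kappa_z(u)\big(1+O(\eta^{-1})\big),\quad
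|\nabla_uX|\le\frac{C\kappa_z(u)}\eta,\quad
|\nabla_uQ|\le\frac{C(|R|+E)\kappa_z(u)}\eta.
\]
\end{lemma}

\begin{proof}
On the real line, $\nabla_uh/\pi$ is a probability density supported in $[u-b,u+a]$. This gives the first estimate. With $y=z-u$, adding the box multiplies $H$ by
\[
\frac{(y-a)(y+b)}{y(y+\gamma)}=1-\frac1{y(y+\gamma)}.
\]
This gives the second estimate, and also
\[
\nabla_uQ=\frac1{y(y+\gamma)}\Big(tG-H+\frac{tG}{(y-a)(y+b)}\Big).
\]
Finally, $|tG-H|\le|R|+E$ and $|tG|\le|w|+E\le|R|/\sin\theta+E$.
\end{proof}

The last lemma is a variant of Pleijel's inequality \cite{Pl}.

\begin{lemma}\label{lem:Pl}
There is an absolute constant $C_0$ such that, for real $x$ with $|x-\Re z|\le\eta$,
\[
|h(x)-h(z)|\le C_0\,\eta\,\big(\sin\theta+|X(z)|\big).
\]
\end{lemma}

\begin{proof}
Put $v=(u-\Re z)/\eta$. Integration by parts and \eqref{eq:X} give
\[
h(x)-h(z)-\eta\Re X=\frac1\pi\int h'(u)\Big[\arctan v-\frac\pi2\operatorname{sgn}(u-x)+\frac v{1+v^2}\Big]du.
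\]
The bracket is bounded in modulus by $C/(1+v^2)=C\eta\kappa_z(u)$. Moreover, $|h'|$ is at most $\xi+\bar\xi$ and at most $2\pi-\xi-\bar\xi$. The harmonic extensions of these two functions are $2\theta+\Im X$ and $2(\pi-\theta)-\Im X$.
\end{proof}

\section{A local law for tilted measures}\label{sec:local}

Fix $B\ge1$. In this section and the next, constants may depend on $B$. For $s\in(0,1]$ and $r>0$, put
\begin{gather*}
\Theta=\{\theta\in(0,\pi):\ s/B\le\sin\theta\le Bs\},\\
z_\theta=2N\cosh(r+i\theta),\qquad \eta_r=Ns\sinh r.
\end{gather*}
Thus $\Im z_\theta\asymp\eta_r$ on $\Theta$. Let $\chi_1,\dots,\chi_L$ be probability measures on $\Theta$. Let $V_1,\dots,V_L$ be real functions of $\lambda$ such that, for all $\lambda$ and $u$,
\begin{equation}\label{eq:adm}
|\nabla_uV_j|\le B\int\kappa_{z_\theta}(u)\,\chi_j(d\theta).
\end{equation}
For $q\in[-1,1]$ define
\[
Z=\sum_je^{V_j},\qquad \varrho_j=Z^{q-1}e^{V_j},\qquad \langle y\rangle=\frac1Z\sum_ly_l\,e^{V_l}.
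\]
The \emph{tilted law} of the triple $(\lambda,j,\theta)$ is
\[
\PP^t(\lambda)\,\varrho_j(\lambda)\,\chi_j(d\theta)\big/\EE^tZ^q,
\]
and $\tE$ denotes its expectation. Averaging over $j$ given $\lambda$ is then the operation $\langle\cdot\rangle$. Finally, set
\[
E^*(z)=E(z)+\sup_{|\zeta-z|\le\Im z/4}\big(|H-w|+|tG-t/w|\big)(\zeta).
\]

\begin{proposition}\label{prop:local}
There are $K\ge1$ and $C$, depending only on $\alpha$ and $B$, such that if $Ns^3\ge1$ and $r\ge K/(Ns^2)$, then
\[
\tE\big[E^*(z_\theta)^2\big]\le CN^2/\eta_r^2.
\]
\end{proposition}

\begin{proof}
Fix a complex number $\tau$ with $|\tau|\le1/2$, and let $\zeta=\zeta_\theta=z_\theta+\tau\Im z_\theta$. By Cauchy's formula, it suffices to prove $\tE\,E(\zeta)^2\le CN^2/\eta_r^2$ uniformly in $\tau$. Below, all functions are evaluated at $\zeta$, and $\|\cdot\|_p$ refers to the tilted law.

We have $\eta_r\ge s\eta_r\ge K$. We take $K$ so large that Lemma~\ref{lem:box} applies at $\zeta$ and $|\nabla_uV_j|\le1$. All functions involved then grow at most exponentially in $|\lambda|$, so all moments below are finite. Until $K$ is fixed in Step 3, constants do not depend on it.

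\emph{Step 1: orders of magnitude.} Put
\[
\rho=Nse^{-r},\qquad \cR=N(s+\sinh r),\qquad A=\sqrt{\rho\cR}/\eta_r.
\]
Harnack's inequality for $\arg w$ and $\pi-\arg w$ gives $\sin\arg w(\zeta)\asymp s$. Since $\Im\zeta\asymp\eta_r$, we deduce that $|w|\asymp Ne^r$, $|\Im(t/w)|\asymp\rho$ and $|R|\asymp\cR$. Also $\kappa_{z_\theta}\asymp\kappa_\zeta$. We claim that
\begin{equation}\label{eq:A}
\rho/\eta_r\le A,\qquad \cR/(s\eta_r^2)\le CA.
\end{equation}
The first inequality holds because $\rho\le\cR$. The second is equivalent to
\[
e^r(s+\sinh r)\le CN^2s^5\sinh^2r.
\]
The left side is at most $C(s+\sinh r+\sinh^2r)$. Each of these three terms is at most $N^2s^5\sinh^2r$, because $Ns^3\ge1$ and $Ns^2\sinh r\ge1$.

\emph{Step 2: a closed inequality.} Let
\[
\cQ=\|Q\|_4,\qquad U=\rho+\cQ/s,\qquad U'=\cR+\cQ/s,
\]
and let $I=-t\Im G=t\int\kappa_\zeta\,d\mu_\lambda$. Lemma~\ref{lem:stab} gives $\|E\|_4\le C\cQ/s$, and therefore
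\[
\|I\|_4+\|\Im(H-\zeta)\|_4\le CU,\qquad \big\||R|+E\big\|_4\le CU'.
\]
Put $T=|Q|^2\overline Q$. Apply \eqref{eq:loop} at $\zeta$ with $F=\varrho_jT$, integrate against $\chi_j$ and sum over $j$. This yields
\begin{equation}\label{eq:three}
\cQ^4=\tE\big[T(Q-P)\big]-t\,\tE\int\Big(T\,\frac{\nabla_u\varrho_j}{\varrho_j}+\frac{\varrho_j(\lambda+u)}{\varrho_j(\lambda)}\,\nabla_uT\Big)\frac{\mu_\lambda(du)}{\zeta-u}.
\end{equation}
We bound the three terms in turn. First,
\[
|P-Q|\le C\int\frac{\nu_\lambda(do)}{|\zeta-o|^2}\le\frac{C\Im(H-\zeta)}{\eta_r},
\]
so the first term is at most $C\cQ^3U/\eta_r$. Next,
\begin{equation}\label{eq:ratio}
\varrho_j(\lambda+u)/\varrho_j(\lambda)=e^{\nabla_uV_j}\big\langle e^{\nabla_uV}\big\rangle^{q-1}.
\end{equation}
This ratio is bounded, and it differs from $1$ by at most $C(|\nabla_uV_j|+\langle|\nabla_uV|\rangle)$. By \eqref{eq:adm},
\[
t\int\frac{|\nabla_u\varrho_j|}{\varrho_j}\,\mu_\lambda(du)\le C\big(J_j+\langle J\rangle\big),\qquad J_j=\int I(\zeta_\theta)\,\chi_j(d\theta).
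\]
Under the tilted law, $J_j$ and $\langle J\rangle$ are the conditional expectations of $I$ given $(\lambda,j)$ and given $\lambda$. Their $L^4$ norms are thus at most $CU$, whatever the value of $L$. So the second term is also at most $C\cQ^3U/\eta_r$.

For the third term, we use $|\nabla_uT|\le C(|Q|+|\nabla_uQ|)^2|\nabla_uQ|$ and Lemma~\ref{lem:box}. They give
\[
t\int\frac{|\nabla_uT|}{|\zeta-u|}\,\mu_\lambda(du)\le C\Big(|Q|+\frac{|R|+E}{\eta_r^2}\Big)^2\frac{(|R|+E)\,I}{\eta_r^2}.
\]
By Hölder's inequality, \eqref{eq:three} now implies
\begin{equation}\label{eq:closed}
\cQ^4\le C\cQ^3\,\frac U{\eta_r}+C\Big(\cQ+\frac{U'}{\eta_r^2}\Big)^2\frac{UU'}{\eta_r^2}.
\end{equation}

\emph{Step 3: conclusion.} Suppose that $\cQ\ge KA$. Then \eqref{eq:A} and $s\eta_r\ge K$ give
\[
\frac U{\eta_r}\le\frac{2\cQ}K,\qquad \frac{U'}{\eta_r^2}\le C\cQ,\qquad
\frac{UU'}{\eta_r^2}\le A^2+\frac{2\cR\cQ}{s\eta_r^2}+\frac{\cQ^2}{K^2}\le\frac{C\cQ^2}K.
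\]
So \eqref{eq:closed} gives $1\le C/K$. We fix $K$ so large that this is false. Then $\cQ\le KA$, and the second bound of Lemma~\ref{lem:stab} yields
\[
\|E\|_2\le\frac{CNe^rA}\cR+\frac{CA^2}{s^2\cR}
=\frac{CN}{\eta_r}\Big(\sqrt{\frac{se^r}{s+\sinh r}}+\frac{e^{-r}}{s\eta_r}\Big)\le\frac{CN}{\eta_r}.\qedhere
\]
\end{proof}

\section{Comparison with a Gaussian field}\label{sec:comp}

\subsection{Statement}
Let $\cG_r(\theta)=\sum_{k\ge1}\Xi_k\,k^{-1/2}e^{-kr}\sin(k\theta)$. The mode $k=1$ is present because $|\lambda|$ fluctuates under $\PP^t$. The covariance of this field is
\[
\cC_r(\theta,\theta')=\sum_{k\ge1}\frac{e^{-2kr}}k\sin(k\theta)\sin(k\theta')
=\frac14\log\Big(1+\frac{\sin\theta\sin\theta'}{\sinh^2r+\sin^2\frac{\theta-\theta'}2}\Big).
\]
In particular, for $\theta,\theta'\in\Theta$ and $r\le1$,
\begin{equation}\label{eq:cov}
\cC_r(\theta,\theta')=\frac12\log_+\frac s{r+|\theta-\theta'|}+O(1).
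\end{equation}

\begin{theorem}\label{th:comp}
There are $K\ge1$ and $C$, depending only on $\alpha$ and $B$, with the following property. Let $Ns^3\ge BK$, $r_*=K/(Ns^2)$ and $q\in[-1,1]$. Let $\sigma_1,\dots,\sigma_L$ be signed measures on $\Theta$ whose total variations satisfy $\|\sigma\|:=\max_j\|\sigma_j\|\le B$. Then
\[
\bigg|\log\EE^t\Big(\sum_je^{\int h(2N\cos\theta)\,\sigma_j(d\theta)}\Big)^q
-\log\EE\Big(\sum_je^{\int\cG_{r_*}\,d\sigma_j}\Big)^q\bigg|\le C\|\sigma\|.
\]
\end{theorem}

The rest of the section is devoted to the proof. Put $\chi_j=|\sigma_j|/\|\sigma_j\|$, with an arbitrary choice if $\sigma_j=0$. By Lemma~\ref{lem:box}, the two families $(V_j)$ used below satisfy \eqref{eq:adm} with $B$ replaced by $C_1B$, where $C_1\ge1$ depends only on $\alpha$. We choose $K$ so that Proposition~\ref{prop:local} applies with the constant $C_1B$, and so that $\Im z_\theta\ge8(a+b)$ for $r\ge r_*$.

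\subsection{Interpolation along scales}
For $r\ge r_*$, let $Y_r$ be a centered Gaussian field, independent of $\lambda$, with covariance $\cC_{r_*}-\cC_r$. This kernel is positive semidefinite, as its series shows. Set
\[
V_j=\int\big(h(z_\theta)+Y_r(\theta)\big)\,\sigma_j(d\theta),\qquad \Phi(r)=\EE\,Z^q.
\]
Here $\EE$ averages over both $\lambda$ and $Y_r$, and we include $Y_r$ in the tilted law as well. Applying Proposition~\ref{prop:local} conditionally on $Y_r$ and averaging, we get
\begin{equation}\label{eq:ll}
\tE\,E^*(z_\theta)^2\le CN^2/\eta_r^2,\qquad\text{and hence}\qquad \tE\,I(z_\theta)\le CN,
\end{equation}
where $I=-t\Im G$ as before. We claim that
\begin{equation}\label{eq:deriv}
\Big|\frac{\Phi'(r)}{\Phi(r)}\Big|\le C\|\sigma\|\Big(\frac s{r^2+s^2}+\frac N{\eta_r^2}\Big).
\end{equation}

\emph{Step 1: the derivative.} The Chebyshev polynomials $U_{k-1}(u/2N)$, $k\ge1$, are orthonormal for $\bar\mu$. Their generating function gives
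\[
N\kappa_{z_\theta}(u)=\sum_{k\ge1}e^{-kr}\sin(k\theta)\,U_{k-1}(u/2N).
\]
Consequently $-\frac12\partial_r\cC_r(\theta,\theta')=t\int\kappa_{z_\theta}\kappa_{z_{\theta'}}\,d\bar\mu$. Define
\[
\kappa_j=\int\kappa_{z_\theta}\,\sigma_j(d\theta),\qquad
\bar\Gamma_{jl}=t\int\kappa_j\kappa_l\,d\bar\mu,\qquad
\Gamma_{jl}=t\int\kappa_j\kappa_l\,d\mu_\lambda.
\]
By \eqref{eq:X} and Gaussian integration by parts,
\begin{equation}\label{eq:Phi}
\Phi'(r)=q\sum_j\EE\,\varrho_j\Big[-\int\Im(RX)(z_\theta)\,\sigma_j(d\theta)+\bar\Gamma_{jj}+(q-1)\langle\bar\Gamma_{j\cdot}\rangle\Big].
\end{equation}
Differentiation under the expectation is legitimate, because all terms grow at most exponentially in $|\lambda|$ and in the Gaussian variables.

\emph{Step 2: replacing $RX$ by $P$.} Lemma~\ref{lem:stab} gives $RX=Q+O(E^2/N)$. The difference $P-Q$ is the increment of $H-z=(H-w)-t/w$ between $z$ and $z-\gamma$. By Cauchy's estimates, the increment of $H-w$ is $O(E^*/\eta_r)$. Since $|t/w|\le N$, they also show that the increment of $-t/w$ is
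\[
-\frac\gamma{e^{2(r+i\theta)}-1}+O(N/\eta_r^2).
\]
The imaginary part of the explicit term has modulus $|\gamma\sin2\theta|/\big(4(\sinh^2r+\sin^2\theta)\big)$. With \eqref{eq:ll}, this gives
\begin{equation}\label{eq:s2}
\tE\,\big|\Im(RX-P)(z_\theta)\big|\le C\Big(\frac s{r^2+s^2}+\frac N{\eta_r^2}\Big).
\end{equation}

\emph{Step 3: the loop equation.} Take $F=\varrho_j$ in \eqref{eq:loop}, pass to imaginary parts and integrate against $\sigma_j$:
\[
\EE\,\varrho_j\int\Im P(z_\theta)\,\sigma_j(d\theta)=t\,\EE\int\nabla_u\varrho_j\;\kappa_j(u)\,\mu_\lambda(du).
\]
By \eqref{eq:ratio} and Lemma~\ref{lem:box},
\[
\nabla_u\varrho_j/\varrho_j=\kappa_j(u)+(q-1)\langle\kappa_\cdot(u)\rangle+O(\eta_r^{-2}).
\]
Moreover $t\int|\kappa_j|\,d\mu_\lambda\le\|\sigma\|\int I(z_\theta)\,\chi_j(d\theta)$. So \eqref{eq:ll} implies
\begin{multline}\label{eq:s3}
\sum_j\EE\,\varrho_j\int\Im P(z_\theta)\,\sigma_j(d\theta)\\
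=\Phi(r)\Big(\tE\big[\Gamma_{jj}+(q-1)\langle\Gamma_{j\cdot}\rangle\big]+O\big(\|\sigma\|N/\eta_r^2\big)\Big).
\end{multline}

\emph{Step 4: replacing $\Gamma$ by $\bar\Gamma$.} Let $f=tG-t/w$, the Cauchy transform of $t(\mu_\lambda-\bar\mu)$. For $z=z_\theta$ and $z'=z_{\theta'}$, partial fractions give
\[
t\int\kappa_z\kappa_{z'}\,d(\mu_\lambda-\bar\mu)=\frac12\Re\bigg(\frac{f(z)-f(z')}{z-z'}-\frac{f(z)-\overline{f(z')}}{z-\overline{z'}}\bigg).
\]
This is $O\big((E^*(z)+E^*(z'))/\eta_r\big)$. Indeed, the denominators have modulus at least $c\eta_r$, except for the first one when $|z-z'|\le\Im z/8$. In that case Cauchy's estimate applies. An index drawn according to $\langle\cdot\rangle$ has the same joint law with $\lambda$ as $j$ does. Hence, by \eqref{eq:ll},
\begin{equation}\label{eq:s4}
\tE\big[|\Gamma_{jj}-\bar\Gamma_{jj}|+\langle|\Gamma_{j\cdot}-\bar\Gamma_{j\cdot}|\rangle\big]\le C\|\sigma\|^2N/\eta_r^2.
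\end{equation}
Inserting \eqref{eq:s2}, \eqref{eq:s3} and \eqref{eq:s4} in \eqref{eq:Phi}, the main terms cancel and we obtain \eqref{eq:deriv}.

Now
\[
\int_{r_*}^\infty\Big(\frac s{r^2+s^2}+\frac N{\eta_r^2}\Big)dr\le\frac\pi2+\frac1{Ns^2r_*}\le\frac\pi2+1.
\]
Since $|h(z)|\le(|\lambda|+t)/\Im z$, dominated convergence shows that $\Phi(r)$ tends to the Gaussian expectation in Theorem~\ref{th:comp} as $r\to\infty$. So $\log\Phi(r_*)$ is within $C\|\sigma\|$ of the logarithm of that expectation.

\subsection{Descent to the real line}
Take $r=r_*$, so that $Y_r=0$. For $|v|\le C_0$, put
\[
V_j^{v}=\int h(z_\theta)\,\sigma_j(d\theta)+v\int\Im z_\theta\;|X(z_\theta)|\,|\sigma_j|(d\theta),
\]
and let $\Psi(v)=\EE^t\big(\sum_je^{V_j^v}\big)^q$. Then $\Psi(0)=\Phi(r_*)$. Apply Lemma~\ref{lem:stab}, and Proposition~\ref{prop:local} for the family $(V_j^v)$:
\[
|\Psi'(v)/\Psi(v)|\le C\|\sigma\|\,\eta_{r_*}\,\tE|X(z_\theta)|\le C\|\sigma\|.
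\]
Since $r_*\le s/B\le\sin\theta$, Lemma~\ref{lem:Pl} applies to $x=2N\cos\theta$ and $z=z_\theta$. As $\Im z_\theta\sin\theta\le C$, it gives
\[
V_j^{-C_0}-C\|\sigma\|\le\int h(2N\cos\theta)\,\sigma_j(d\theta)\le V_j^{C_0}+C\|\sigma\|.
\]
The function $(\sum_je^{V_j})^q$ is monotone in the $V_j$, so Theorem~\ref{th:comp} follows. \qed

\section{Jack measure: the distance to the limit shape}\label{sec:max}

\subsection{The Gaussian input}
Let $(\varphi_j)_{j\le L}$, $L\ge10$, be a centered Gaussian vector such that
\begin{equation}\label{eq:logcor}
\Big|\Cov(\varphi_j,\varphi_l)-\frac12\log\frac L{1+|j-l|}\Big|\le C_2.
\end{equation}
Put $m(L)=\log L-\frac34\log\log L$. The following bounds hold for $y\ge1$, $y'\ge0$ and $S\subset\{1,\dots,L\}$, with constants depending only on $C_2$:
\begin{align}
\PP\big(\max\nolimits_S\varphi\ge m(L)+y-y'\big)&\le C(|S|/L)^{1/2}\,y\,e^{-2(y-y')},\label{eq:G1}\\
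\PP\big(\max\varphi\ge m(L)+y\big)&\ge c\,y\,e^{-2y}\qquad\text{if }2y^2\le\log L,\label{eq:G2}\\
\PP\big(\max\varphi\le m(L)-y\big)&\le Ce^{-cy}.\label{eq:G3}
\end{align}
The first two are \cite[Proposition 1.1 and Lemma 2.2]{DRZ} for the field $\sqrt2\varphi$ in dimension one. The third is \cite[Theorem 1.1]{Ac} for the piecewise linear interpolation of that field.

Define the soft maximum $F_\beta(\varphi)=\beta^{-1}\log\sum_je^{\beta\varphi_j}$. For every vector $\varphi$ we have $\sum_j e^{10\varphi_j}\le e^{5\max\varphi}\sum_j e^{5\varphi_j}$, and therefore
\begin{equation}\label{eq:sandwich}
2F_{10}(\varphi)-F_5(\varphi)\le\max\varphi\le F_{10}(\varphi)\le F_5(\varphi).
\end{equation}

\begin{lemma}\label{lem:soft}
Assume \eqref{eq:logcor}. There is $c_0\in(0,1)$, depending only on $C_2$, such that
\[
\EE\,e^{p(F_\beta(\varphi)-m(L))}\le C_p\qquad\text{for }\beta\in\{5,10\}\text{ and }-c_0\le p<2.
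\]
\end{lemma}

\begin{proof}
For $p\le0$, use \eqref{eq:G3} and \eqref{eq:sandwich}. For $p>0$, let $e_j$ be standard exponential variables, independent of each other and of $\varphi$. Set $Y=\max_j(\varphi_j-\beta^{-1}\log e_j)$. Given $\varphi$, the variable $e^{-\beta Y}$ is exponential with rate $e^{\beta F_\beta}$. Hence $\PP(Y\ge F_\beta\mid\varphi)=1-1/e$.

Let $S_0=\{1,\dots,L\}$ and $S_k=\{j:e_j\le e^{-\beta k}\}$ for $k\ge1$. Then $Y\le\max_k(\max_{S_k}\varphi+k+1)$ and $\EE|S_k|\le Le^{-\beta k}$. By \eqref{eq:G1} and Jensen's inequality,
\[
\PP\big(F_\beta\ge m(L)+y+1\big)\le C\sum_{k\ge0}e^{-\beta k/2}\,y\,e^{-2(y-k)}\le Cye^{-2y}.\qedhere
\]
\end{proof}

\subsection{Dyadic blocks}\label{sub:blocks}
Transposition of diagrams exchanges $\alpha$ with $1/\alpha$ and $x$ with $-x$. For upper bounds it therefore suffices to consider $x\ge0$. We may also assume that $N$ is large.

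Let $K$ be given by Theorem~\ref{th:comp} for $B=10$. Put $s_\ell=2^{-\ell}$, and let $\ell_*$ be the largest $\ell$ with $Ns_\ell^3\ge10K$. For $0\le\ell\le\ell_*$, let
\[
\Theta_\ell=[\pi s_\ell/4,\ \pi s_\ell/2],\qquad L_\ell=\lceil Ns_\ell^3\rceil.
\]
Choose $L_\ell$ equally spaced angles $\theta_j$ in $\Theta_\ell$, including both endpoints. We call the points $2N\cos\theta_j$ the grid of block $\ell$.

Consecutive grid points $x_1<x_2$ of this block satisfy $x_2-x_1\le C/s_\ell$. Between them, $h'\le\bar\xi\le Cs_\ell$. Hence
\begin{equation}\label{eq:grid}
h(x_2)-C\le h(x)\le h(x_1)+C\qquad(x_1\le x\le x_2).
\end{equation}
Let $x_*$ be the rightmost of all grid points. Then $\int_{x_*}^\infty\bar\xi\le CNs_{\ell_*}^3\le C$. Since $h'\le\bar\xi$ and $h$ vanishes at infinity,
\begin{equation}\label{eq:edge}
-C\le h(x)\le h(x_*)+C\qquad(x\ge x_*).
\end{equation}

\subsection{The tail bound in Theorem~\ref{th:max}}
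Fix a sign $\pm$. Let $F_{\beta,\ell}$ be the soft maximum of the values of $\pm h$ on the grid of block $\ell$. By \eqref{eq:cov}, the corresponding values of $\cG_{r_*}$ satisfy \eqref{eq:logcor} with $L=L_\ell$ and $C_2$ depending only on $\alpha$. Apply Theorem~\ref{th:comp} with $\sigma_j=\pm\beta\delta_{\theta_j}$ and $q=p/\beta$. Together with Lemma~\ref{lem:soft}, it gives
\begin{equation}\label{eq:exp}
\EE^t\,e^{p(F_{\beta,\ell}-m(L_\ell))}\le C_p\qquad\text{for }\beta\in\{5,10\}\text{ and }-c_0\le p<2.
\end{equation}

For $L\ge10$, the derivative of $m$ with respect to $\log L$ is at least $1/2$. Thus $m(L_\ell)\le m(N)-\ell+C$. By \eqref{eq:sandwich}, \eqref{eq:grid} and \eqref{eq:edge},
\[
\sup_{x\ge0}(\pm h)\le C+\max\big(0,\ \max_\ell F_{5,\ell}\big).
\]
Taking $p=1$ in \eqref{eq:exp}, and adding the contribution of $x\le0$, we find for $y\ge0$
\[
\PP^t\big(\sup(\pm h)>m(N)+y\big)\le C\sum_{\ell\ge0}e^{-y-\ell}\le Ce^{-y}.
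\]
In the other direction, $\sup(\pm h)\ge2F_{10,0}-F_{5,0}$ and $m(L_0)=m(N)+O(1)$. So \eqref{eq:exp} gives
\[
\PP^t\big(\sup(\pm h)<m(N)-y\big)\le Ce^{-cy}.
\]
Both events are monotone in $\lambda$. By \eqref{eq:mono}, the same bounds hold under $\PP_n$ with $N=\sqrt n$. There,
\[
2\sup(\pm h)=\pi\sqrt n\,\sup\big(\pm(\omega_n-\Omega)\big),\qquad 2m(N)=\log n-\tfrac32\log\log n+O(1).
\]
This proves the bound for the two signed suprema, and hence for their maximum. \qed

\subsection{Optimality in Theorem~\ref{th:max}}
Suppose that $\sqrt n\,\cM_n-a_n\to0$ in probability. By the tail bound, $\pi a_n=2m(\sqrt n)+O(1)$. So there is a sign for which $\pi\sqrt n\sup(\pm(\omega_n-\Omega))\le2m(\sqrt n)+C$ with probability tending to $1$. Note that
\begin{equation}\label{eq:lip}
0\le\partial_N\big(N\Omega(x/N)\big)\le4/\pi.
\end{equation}
Conditioning on $|\lambda|$, we deduce that with $\PP^t$-probability tending to $1$,
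\[
\sup(\pm h)\le m(N)+CT,\qquad T=1+\big||\lambda|-t\big|/N.
\]
On this event, \eqref{eq:sandwich} gives $2(F_{10,0}-m(N))\le CT+F_{5,0}-m(N)$.

Let $1\le p<2$. By \eqref{eq:exp}, the variables $e^{p(F_{10,0}-m(N))}$ are uniformly integrable. Also, $T$ has bounded exponential moments of every order. Hölder's inequality and \eqref{eq:exp} with exponent $3/2$ now give
\[
\limsup_{t\to\infty}\EE^te^{p(F_{10,0}-m(N))}\le\limsup_{t\to\infty}\EE^te^{CT+(F_{5,0}-m(N))_+}\le C,
\]
with $C$ independent of $p$. On the other hand, the constant in Theorem~\ref{th:comp} does not depend on $q$. By that theorem, \eqref{eq:G2} and \eqref{eq:sandwich}, the left side is at least $c\int_1^\infty ye^{(p-2)y}dy$. Letting $p\uparrow2$ gives a contradiction. \qed

\section{Jack measure: central limit theorems}\label{sec:clt}

The case $L=q=1$ of Theorem~\ref{th:comp} reads
\begin{equation}\label{eq:Laplace}
\log\EE^t\exp\int h(2N\cos\theta)\,\sigma(d\theta)=\frac12\iint\cC_{r_*}\,d\sigma\,d\sigma+O(\|\sigma\|).
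\end{equation}
Taking $\sigma=v\delta_\theta$ and letting $v\to0$, we obtain
\begin{equation}\label{eq:mean}
\EE^th(2N\cos\theta)=O(1)\qquad\text{when }N\sin^3\theta\ge C.
\end{equation}

\subsection{Values at points}

\begin{proof}[Proof of Theorem~\ref{th:point}]
Fix $v\in\RR^d$. Apply \eqref{eq:Laplace} with $t=n$ and $\sigma=\sqrt{2/\log L_n}\sum_jv_j\delta_{\theta_j}$. By \eqref{eq:cov}, the right side tends to $\frac12\sum_{j,l}v_jv_l\Sigma_{jl}$. This proves the statement for the diagram $\lambda^{(\Pi(n))}$.

It remains to show that $\omega_{\lambda^{(n)}}(x)-\omega_{\lambda^{(\Pi(n))}}(x)$ is tight for $x=2\sqrt n\cos\theta_j$. Fix $M\ge1$ and put $t_\pm=n\pm M\sqrt n$. For large $n$, we have $\Pi(t_-)\le n\le\Pi(t_+)$ with probability at least $1-C/M^2$. On this event, the difference is bounded in modulus by the nonnegative variable
\[
\omega_{\lambda^{(\Pi(t_+))}}(x)-\omega_{\lambda^{(\Pi(t_-))}}(x).
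\]
Write $x=2\sqrt{t_\pm}\cos\theta_\pm$. Then $\sin^2\theta_\pm=\sin^2\theta_j+O(M/\sqrt n)\sim\sin^2\theta_j$. So \eqref{eq:mean} applies at both times, and by \eqref{eq:lip} this variable has mean $O(M)$. Tightness follows from Markov's inequality.
\end{proof}

\subsection{Rough test functions}

\begin{lemma}\label{lem:Lp}
For $1<p<\infty$, uniformly in $n$,
\[
\EE_n\Big(\int_{-2}^2g\,\Delta_n\Big)^2\le C_p\|g\|_{L^p[-2,2]}^2,\qquad
\EE_n\sup_{|x|\ge2}\Delta_n(x)^2\le C.
\]
\end{lemma}

\begin{proof}
We use the blocks of Section~\ref{sub:blocks} with $t=n$, and again consider only $x\ge0$. At the point $x_*$, the variance \eqref{eq:cov} is bounded. By \eqref{eq:Laplace} and \eqref{eq:mono}, $\EE_ne^{\pm h(x_*)}\le C$. Then \eqref{eq:edge} gives
\begin{equation}\label{eq:out}
\EE_n\sup_{x\ge x_*/N}\Delta_n(x)^2\le C.
\end{equation}
This contains the second claim.

For the first claim, we may assume that $g\ge0$ and $\|g\|_p=1$. The interval $D_\ell=2\cos\Theta_\ell$ has length $|D_\ell|\asymp4^{-\ell}$. The function $g_\ell=|D_\ell|^{1/p-1}g\,1_{D_\ell}$ has integral at most $1$. Let $\sigma$ be the measure on $\Theta_\ell$ that corresponds to $g_\ell(x)\,dx$. For $x=2\cos\theta$ and $x'=2\cos\theta'$ in $D_\ell$, \eqref{eq:cov} gives
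\[
\cC_{r_*}(\theta,\theta')\le C+\frac12\log\frac{|D_\ell|}{|x-x'|}.
\]
By Hölder's inequality, $\iint\cC_{r_*}\,d\sigma\,d\sigma\le C_p$. Since $g_\ell\ge0$, we can combine \eqref{eq:Laplace} with \eqref{eq:mono} to get $\EE_n\exp(\pm\pi\int g_\ell\Delta_n)\le C_p$. So $\int_{D_\ell}g\Delta_n$ has norm at most $C_p4^{-\ell(1-1/p)}$ in $L^2(\PP_n)$. We sum over $\ell$, and use \eqref{eq:out} on the rest of $[0,2]$.
\end{proof}

The argument for \eqref{eq:out} also gives the tightness asserted after Theorem~\ref{th:point}.

\begin{proof}[Proof of Theorem~\ref{th:Lp}]
The mean of $\Delta_\infty$ is bounded, and its covariance is $O(1+|\log|x-x'||)$. By Hölder's inequality, $\Delta_\infty$ also satisfies the first bound of Lemma~\ref{lem:Lp}. This defines $\int g\Delta_\infty$ for $g\in L^p$.

Write $\Delta_n=\Delta_n^{\rm in}+\Delta_n^{\rm out}$, where $\Delta_n^{\rm in}=\Delta_n1_{[-2,2]}$. Note that $\Delta_n^{\rm out}\ge0$. Let $f_k(x)=(x/2)^{2k}$. For $l\le k$,
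\[
0\le\int f_l\,\Delta_n^{\rm out}\le\int f_k\,\Delta_n-\int f_k\,\Delta_n^{\rm in}.
\]
By \eqref{eq:DF} and Lemma~\ref{lem:Lp}, for every $\delta>0$,
\[
\limsup_{n\to\infty}\PP_n\Big(\int f_l\,\Delta_n^{\rm out}>\delta\Big)\le C\delta^{-2}\|f_k\|^2_{L^2[-2,2]}.
\]
Letting $k\to\infty$, we see that $\int f_l\Delta_n^{\rm out}\to0$ in probability for every $l\ge0$. This has two consequences. First, by the second bound of Lemma~\ref{lem:Lp}, $\|\Delta_n^{\rm out}\|_{p'}\to0$ in probability for all $1\le p'<\infty$. Second, \eqref{eq:DF} holds with $\Delta_n^{\rm in}$ in place of $\Delta_n$.

By density and Lemma~\ref{lem:Lp}, the latter convergence extends from polynomials to $L^p[-2,2]$ for $1<p<\infty$, and hence to bounded $g$. Together with the first consequence, this proves the first assertion.

For the second assertion, let $k_\varepsilon$ be the Bessel kernel with Fourier transform $(1+y^2)^{-\varepsilon/2}$. It belongs to $L^p$ for some $p>1$ and decays exponentially. Lemma~\ref{lem:Lp} gives
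\[
\EE_n\|\Delta_n^{\rm in}\|^2_{H^{-\varepsilon}}=\int\EE_n\,(k_\varepsilon*\Delta_n^{\rm in})(x)^2\,dx
\le C_p\int\|k_\varepsilon(x-\cdot)\|^2_{L^p[-2,2]}\,dx<\infty,
\]
uniformly in $n$. For distributions supported in $[-2,2]$, the embedding $H^{-\varepsilon/2}\subset H^{-\varepsilon}$ is compact. As $\varepsilon$ is arbitrary, $\Delta_n^{\rm in}$ is tight in every $H^{-\varepsilon}$. The first assertion identifies the limit, and $\Delta_n^{\rm out}\to0$ in $L^2(\RR)$ in probability.
\end{proof}

\appendix

\section{Speed of convergence for Jack characters}

We prove Theorem~\ref{th:BE}. Constants may now depend on $d$. We keep the exchangeable pair of \cite{DF} and refine the last step of Stein's method. The refinement uses a symmetry argument as in Fang and Koike \cite{FK} and an $L^2$ bound on second derivatives as in Schulte and Yukich \cite{SY}.

\subsection{The exchangeable pair}
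Sections 7.2--7.4 of \cite{DF} provide an exchangeable pair $(W,W^*)$ whose difference $D=W^*-W$ has the following properties:
\begin{itemize}
\item $\EE[D_k\mid W]=-\frac knW_k$;
\item $\EE D_kD_l=\frac{k+l}n\,\EE W_kW_l$ and $\EE W_kW_l=\delta_{kl}+O(n^{-1/2})$;
\item $\Var\EE[D_kD_l\mid W]=O(n^{-3})$;
\item $|D|\le Cn^C$ always, and $|D|\le C_3n^{-1/2}$ outside an event of probability $O(e^{-c\sqrt n})$.
\end{itemize}
Thus $S_{kl}=\frac n{2k}\EE[D_kD_l\mid W]-\delta_{kl}$ satisfies $\|S_{kl}\|_2=O(n^{-1/2})$.

For a smooth function $\phi$, exchangeability gives $\EE W_k\phi(W)=\frac n{2k}\EE D_k(\phi(W^*)-\phi(W))$. We expand the difference by the trapezoid rule on the segment $[W,W^*]$. The two endpoints contribute equally, again by exchangeability. Hence
\begin{equation}\label{eq:Stein}
\EE\big[W_k\phi(W)-\partial_k\phi(W)\big]=\sum_l\EE\,S_{kl}\,\partial_l\phi(W)+O\Big(n\,\EE|D|^4\sup_{[W,W^*]}|\nabla^3\phi|\Big).
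\end{equation}

\subsection{The upper bound}
Let $\dist$ be the supremum in Theorem~\ref{th:BE}. For a convex set $A$, put
\[
f_u(y)=\PP(\sqrt{1-u}\,y+\sqrt u\,\Xi\in A)-\PP(\Xi\in A).
\]
We use two standard facts; see \cite{Go} and \cite[Section 2]{SY}. The $\rho$-neighbourhood of $\partial A$ has Gaussian measure at most $C\rho$. And for $0<v\le1/2$,
\begin{equation}\label{eq:smooth}
\dist\le C\sup_A|\EE f_v(W)|+C\sqrt v.
\end{equation}
The function $\psi=\int_v^1f_u\,\frac{du}{2(1-u)}$ solves $\sum_k(y_k\partial_k\psi-\partial_k^2\psi)=f_v$. Derivatives of the Gaussian density have integral zero, so for $k=2,4$,
\[
|\nabla^kf_u(y)|\le C(1-u)\,u^{-k/2}\epsilon_u(y),\qquad
\epsilon_u(y)=\exp\Big(-\frac{\operatorname{dist}(\sqrt{1-u}\,y,\partial A)}{\sqrt u}\Big).
\]
A neighbourhood of $\partial A$ is the difference of two nested convex sets. Therefore $\EE\epsilon_u(W)\le C(\sqrt u+\dist)$ for $u\le1/2$, and this bound is trivial for $u>1/2$. Also, $\epsilon_u(y)$ changes by a factor at most $e$ when $y$ moves by at most $\sqrt u$. Integrating over $u$, we obtain
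\[
\|\nabla^2\psi(W)\|_2\le C\big(1+\sqrt{\dist}\,|\log v|\big),\qquad
\EE\sup_{|y-W|\le\sqrt v}|\nabla^4\psi(y)|\le C\Big(\frac1{\sqrt v}+\frac{\dist}v\Big).
\]
Take $v=M^2/n$ with $M\ge\max(C_3,1)$ and $n$ large. Apply \eqref{eq:Stein} to $\phi=\partial_k\psi$ and sum over $k$. The event $|D|>\sqrt v$ contributes $O(n^Ce^{-c\sqrt n})$. By \eqref{eq:smooth},
\[
\dist\le\frac{CM}{\sqrt n}+\frac{C\sqrt{\dist}\,\log n}{\sqrt n}+\frac{C\dist}{M^2},
\]
with $C$ independent of $M$. The middle term is at most $\dist/4+C(\log n)^2/n$. Choosing $M$ large gives $\dist=O(n^{-1/2})$.

\subsection{The lower bound}
Let $d\ge3$. Suppose that, along a subsequence, the distribution functions of $W$ and $\Xi$ differ uniformly by $o(n^{-1/2})$. If $\phi$ is smooth and compactly supported, then so is $y_2\phi-\partial_2\phi$, and its Gaussian mean is zero. Integration by parts shows that its mean at $W$ is $o(n^{-1/2})$. By \eqref{eq:Stein},
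\[
T_n(\phi):=\sqrt n\sum_l\EE\,S_{2l}\,\partial_l\phi(W)\longrightarrow0.
\]
We have $|T_n(\phi)|\le C\|\nabla\phi(W)\|_2$. Moreover $|W|^2$ is uniformly integrable, since $W\to\Xi$ in distribution and the second moments converge. By truncation, $T_n(y_2y_3)\to0$. For this quadratic function \eqref{eq:Stein} has no error term. As $\EE W_3=0$, we get $\sqrt n\,\EE W_2^2W_3\to0$.

On the other hand, the formulas in \cite[Section 2.5]{DF} give, on diagrams of size $n$,
\[
\Ch_{(2)}^2=\Ch_{(2,2)}+4\Ch_{(3)}-2\gamma\Ch_{(2)}+2n(n-1).
\]
By the orthogonality relations for Jack characters \cite[Section 7.3]{DF}, $\Ch_{(3)}$ is orthogonal under $\PP_n$ to $\Ch_{(2,2)}$, to $\Ch_{(2)}$ and to constants. Therefore
\[
\sqrt n\,\EE W_2^2W_3=2\sqrt3\,\EE W_3^2\longrightarrow2\sqrt3,
\]
a contradiction. \qed

\end{document}
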